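# Möbius disjointness for all continuous skew products on the torus, and for towers of compact Lie group extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Sarnak's conjecture, with ordinary averages, for every map $(x,y)\mapsto(x+\alpha,y+h(x))$ of $\mathbb T^2$ with $h$ continuous. More generally, we prove it for every continuous compact group extension of a uniquely ergodic system that is, measurably, a finite tower of compact Lie group extensions. The general result rests on a new theorem about joinings of $T^p$ and $T^q$ for such towers.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=e^{2\pi it}$ and $\mathbb E_{n\le N}=\frac1N\sum_{n=1}^N$. The letters $p,q,\ell$ denote primes. A homeomorphism $T$ of a compact metric space $X$ is *Möbius disjoint* if
$$\mathbb E_{n\le N}\,\mu(n)f(T^nx)\to0\qquad\text{for all }f\in C(X),\ x\in X.$$
Sarnak conjectured that this holds whenever $T$ has zero entropy. A basic test case is the family
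$$T(x,y)=(x+\alpha,\ y+h(x)),\qquad h:\mathbb T\to\mathbb T\text{ continuous}.\tag{1.1}$$

### Previous results

Wang [W16] proved disjointness for (1.1) when $h$ is $C^\tau$ with $\tau>2$ and $T$ preserves a measurable section. The later theorem on systems whose invariant measures all have discrete spectrum [HWZ, HWY] removes the smoothness assumption when such a section exists. Without a section, the main known results are these.

* For every $\alpha$, disjointness holds if $h$ is analytic (Liu–Sarnak [LS] under an extra condition, Wang [W17] in general), $C^\infty$ (Huang–Wang–Ye [HWY]), $C^{2+\varepsilon}$ with mean zero (Kanigowski–Lemańczyk–Radziwiłł [KLR]), or $C^{1+\varepsilon}$ (de Faveri [dF]).
* It holds if $h$ is Lipschitz of nonzero degree [KL, W17].
* Chang, Wang and Zhou [CWZ] treat Hölder $h$ of degree zero, under conditions on $\alpha$ and on the Birkhoff sums of $h$. They record the Hölder case of nonzero degree as open.
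* For all continuous $h$, Huang, Tan and Xu [HTX] prove the weaker, *logarithmically averaged* statement, extending work of Frantzikinakis and Host [FH].

The recent work on two-point correlations [OAI] bears on observables with singular spectrum, but the maps (1.1) can have Lebesgue spectrum. We do not use it.

For taller towers, disjointness is known for nilsystems (Green–Tao [GT]). Totally ergodic nilsystems also have *asymptotically orthogonal powers* (AOP) [FFKL], a property introduced in [ALR].

### New results

**Theorem A.** *For every $\alpha\in\mathbb R$ and every continuous $h:\mathbb T\to\mathbb T$, the map (1.1) is Möbius disjoint.*

This removes both hypotheses of [W16] and settles the conjecture for the family (1.1). Section 3 gives a short direct proof. The rest of the paper treats a much larger class.

A *Lie tower* is an ergodic measure-preserving system obtained from the one-point system by finitely many extensions $(y,g)\mapsto(Sy,\phi(y)g)$. At each step the fibre is a compact Lie group with Haar measure, possibly non-abelian or disconnected, and $\phi$ is merely measurable.

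**Theorem B.** *Let $R:Y\to Y$ be a uniquely ergodic homeomorphism which, with its invariant measure, is a measure-theoretic factor of a Lie tower. Let $G$ be a compact metrizable group, let $\phi:Y\to G$ be continuous, and put $T(y,g)=(Ry,\phi(y)g)$ on $X=Y\times G$. Then for every $f\in C(X)$,*
$$\lim_{H\to\infty}\limsup_{N\to\infty}\ \mathbb E_{n\le N}\ \sup_{x\in X}\big|\mathbb E_{r\le H}\,\mu(n+r)f(T^rx)\big|=0.\tag{1.2}$$
*In particular $T$ is Möbius disjoint, uniformly in $x$.*

The map $T$ itself need not be uniquely ergodic.

**Corollary.** *The following are Möbius disjoint:*

*(a) every continuous compact group extension, as above, of any translation on a torus or compact nilmanifold;*

*(b) every map of $\mathbb T^d$ of the form*
$$(x_1,\dots,x_d)\mapsto\big(x_1+\alpha,\ x_2+h_1(x_1),\ \dots,\ x_d+h_{d-1}(x_1,\dots,x_{d-1})\big),$$
*with all $h_i$ continuous, that is uniquely ergodic on the first $d-1$ coordinates.*

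For (a), restrict to the orbit closure of the base point. This is a uniquely ergodic nilsystem, and hence a Lie tower [HK]. In (b), the base with Lebesgue measure is a Lie tower.

Theorem B follows from a purely ergodic statement. A *joining of $T^p$ and $T^q$* is a $T^p\times T^q$-invariant measure on $X\times X$ whose marginals both equal the given measure $\nu$.

**Theorem C.** *Let $(X,\nu,T)$ be a factor of a Lie tower. There is $k\ge1$ such that $T^p$ is ergodic for all $p>k$ and, for every $f\in L^2(\nu)$ orthogonal to the $T^k$-invariant functions,*
$$\lim_{q\to\infty}\ \sup_{p>k,\ p\ne q}\ \sup_{\lambda}\ \sup_{\|g\|_2\le1}\Big|\int f\otimes g\,d\lambda\Big|=0,$$
*where $\lambda$ runs over the joinings of $T^p$ and $T^q$. In particular, every totally ergodic Lie tower has AOP.*

Finally, unique ergodicity cannot be dropped from part (b) of the Corollary, even for $d=3$, without proving the Fourier uniformity conjecture (see [MRT2]), which is open.

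**Proposition D.** *Fix an irrational $\alpha$. If $(x,y,z)\mapsto(x+\alpha,y+h(x),z+y)$ is Möbius disjoint for every continuous $h$, then*
$$\lim_{H\to\infty}\limsup_{N\to\infty}\mathbb E_{n\le N}\sup_{\beta}\big|\mathbb E_{r\le H}\,\mu(n+r)e(\beta r)\big|=0.\tag{1.3}$$

## 2. Arithmetic input

We use two facts about $\mu$. The first is due to Matomäki, Radziwiłł and Tao [MRT]: for each fixed $\beta\in\mathbb R$,
$$\lim_{H\to\infty}\limsup_{N\to\infty}\mathbb E_{n\le N}\big|\mathbb E_{r\le H}\,\mu(n+r)e(\beta r)\big|=0.\tag{2.1}$$

The second is the criterion of Kátai [Ka] and Bourgain–Sarnak–Ziegler [BSZ], in the form used in [ALR]. We recall its proof.

**Lemma 2.1.** *Let $|a(n)|\le1$. Suppose that $\limsup_N|\mathbb E_{n\le N}a(pn)\overline{a(qn)}|\to0$ as $p,q\to\infty$ with $p\neq q$. Then $\mathbb E_{n\le N}\mu(n)a(n)\to0$.*

*Proof.* Given $\varepsilon\in(0,1)$, take finitely many disjoint blocks $\mathcal P=\{p:P<p\le2P\}$. Take them so far out that $|\mathcal P|\ge\varepsilon^{-2}$ and the limsup in the hypothesis is below $\varepsilon^2$. Take enough of them that $L=\sum1/p\ge\varepsilon^{-2}$, where the sum is over all blocks.

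By the Turán–Kubilius inequality, for large $N$,
$$\mathbb E_{n\le N}\mu(n)a(n)=-\frac1{LN}\sum_{\mathcal P}\sum_{p\in\mathcal P}\sum_{m\le N/p}\mu(m)a(pm)+O(\varepsilon).$$
By Cauchy–Schwarz in $m$, the squared modulus of the inner double sum is at most
$$\frac NP\sum_{p,q\in\mathcal P}\Big|\sum_{m\le N/\max(p,q)}a(pm)\overline{a(qm)}\Big|\le\frac{N^2}{P^2}\big(|\mathcal P|+\varepsilon^2|\mathcal P|^2\big).$$
So that double sum is $O(\varepsilon N\sum_{p\in\mathcal P}1/p)$, and the total is $O(\varepsilon)$. ∎

## 3. Proof of Theorem A

By density we may take $f(x,y)=e(k_1x+k_2y)$. Put
$$\phi(x)=e(k_1\alpha+k_2h(x)),\qquad\phi_n(x)=\prod_{0\le i<n}\phi(x+i\alpha).$$
Then $f(T^n(x_0,y_0))=f(x_0,y_0)\,a(n)$ with $a(n)=\phi_n(x_0)$. We must show that $\mathbb E_{n\le N}\mu(n)a(n)\to0$.

If $\alpha$ is rational with denominator $b$, then $a(n+b)/a(n)$ is constant. So $a$ is a finite combination of sequences $e(\beta n)$, and (2.1) applies.

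Assume now that $\alpha$ is irrational. Define a unitary operator on $L^2(\mathbb T)$ by
$$Ug(x)=\phi(x)g(x+\alpha),\qquad\text{so that }U^n1=\phi_n.$$

### Case 1: $U$ has an eigenfunction

This is essentially the known discrete spectrum case. Let $Ug=e(\beta)g$. Since $|g|$ is rotation invariant, we may assume $|g|=1$. Then $\phi_r(x)=e(\beta r)g(x)\bar g(x+r\alpha)$.

Choose a trigonometric polynomial $P$ with $\|\bar g-P\|_1<\varepsilon$. The function
$$D_H(x)=\min_{|s|=1}\mathbb E_{r\le H}\big|\phi_r(x)-s\,e(\beta r)P(x+r\alpha)\big|$$
is continuous. Taking $s=g(x)$ shows that $\int D_H<\varepsilon$. Since $a(n+r)=a(n)\phi_r(x_0+n\alpha)$,
$$\big|\mathbb E_{r\le H}\mu(n+r)a(n+r)\big|\le D_H(x_0+n\alpha)+\sum_m|\hat P(m)|\,\big|\mathbb E_{r\le H}\mu(n+r)e((\beta+m\alpha)r)\big|.$$
Average over $n\le N$, let $N\to\infty$, and then let $H\to\infty$. Equidistribution of $n\alpha$ and (2.1) give $\limsup_N|\mathbb E_{n\le N}\mu(n)a(n)|\le\varepsilon$.

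### Case 2: $U$ has continuous spectrum

Let $\Pi_qg(x)=\frac1q\sum_{j=0}^{q-1}g(x+j/q)$. This is an orthogonal projection. Put $G_q(n)=\|\Pi_q\phi_n\|_2^2$.

**Step 1.** *The limit $m_q=\lim_H\mathbb E_{r\le H}G_q(r)$ exists, and $\lim_H\mathbb E_{r\le H}G_q(pr)=m_q$ for every $p\ne q$.*

For $t\in\frac1q\mathbb Z/\mathbb Z$ define the unitary operator $V_tg(x)=\phi(x+t)\overline{\phi(x)}\,g(x+\alpha)$. Then
$$G_q(n)=\langle\Pi_q\phi_n,\phi_n\rangle=\frac1q\sum_t\langle V_t^n1,1\rangle.$$
By the mean ergodic theorem, it suffices to show that $V_t$ and $V_t^p$ have the same fixed vectors.

Suppose $V_tg=\zeta g$ with $\zeta^p=1$ and $g\ne0$. Again we may assume $|g|=1$. Let $\tilde g(x)=\prod_{i=0}^{q-1}g(x+it)$. The factors involving $\phi$ telescope, so $\tilde g(x+\alpha)=\zeta^q\tilde g(x)$. An irrational rotation has no nontrivial root of unity as an eigenvalue. Hence $\zeta^q=1$, and so $\zeta=1$.

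**Step 2.** *We have $m_q\to0$ as $q\to\infty$.*

For $r\ge0$ we have $\Pi_qU^r\Pi_qg=(\Pi_q\phi_r)\cdot(\Pi_qg)(\cdot+r\alpha)$. Therefore the projections $P_j=U^{-j}\Pi_qU^j$ satisfy $\|P_iP_j\|\le\|\Pi_q\phi_{|i-j|}\|_\infty$. Also $G_q(n+j)=\langle P_j\phi_n,\phi_n\rangle$. So for all $n$ and $J$,
$$\big(\mathbb E_{j\le J}G_q(n+j)\big)^2\le\|\mathbb E_{j\le J}P_j\phi_n\|_2^2\le\mathbb E_{i,j\le J}\|\Pi_q\phi_{|i-j|}\|_\infty.$$
The right side does not depend on $n$, so it also bounds $m_q^2$.

For fixed $r$, continuity gives $\Pi_q\phi_r\to\int\phi_r=\langle U^r1,1\rangle$ uniformly as $q\to\infty$. Hence
$$\limsup_qm_q^2\le\mathbb E_{i,j\le J}|\langle U^{i-j}1,1\rangle|.$$
This tends to $0$ as $J\to\infty$ by Wiener's lemma.

**Step 3.** Let $p\ne q$ and $b(n)=a(pn)\overline{a(qn)}$. By equidistribution of $n\alpha$,
$$\gamma(r):=\lim_N\mathbb E_{n\le N}b(n+r)\overline{b(n)}=\int_{\mathbb T}\phi_{pr}(x_0+pt)\,\overline{\phi_{qr}(x_0+qt)}\,dt.$$
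Replace $t$ by $t+j/q$ and average over $j$. The second factor is unchanged, and the first becomes $(\Pi_q\phi_{pr})(x_0+pt)$. Thus $|\gamma(r)|^2\le G_q(pr)$.

By van der Corput's inequality and Step 1,
$$\limsup_N|\mathbb E_{n\le N}b(n)|^2\le2\limsup_H\mathbb E_{r\le H}|\gamma(r)|\le2\sqrt{m_q}.$$
Step 2 and Lemma 2.1 finish the proof. ∎

## 4. An independence criterion for towers

In Section 3 we passed from averages along multiples of $p$ to averages along all integers, using only that $p$ and $q$ are coprime. This section provides the tool for doing the same in a tower.

Fix an invertible ergodic system $(\Omega,\mathbb P,S)$ on a standard probability space. *Factors* are invariant sub-$\sigma$-algebras, taken modulo null sets. We write $F\in\mathcal Y$ to mean that $F$ is $\mathcal Y$-measurable. Compact groups are metrizable. For a function $F$ with values in a compact group, put $\partial F=(F\circ S)F^{-1}$.

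We use two standard facts about a factor $\mathcal Y$.

**(M)** If $\xi:\Omega\to G$ has $\partial\xi\in\mathcal Y$, then there are a closed subgroup $\Gamma\le G$ and a $G$-valued $u\in\mathcal Y$ such that $u^{-1}\xi$ is Haar distributed on $\Gamma$ and independent of $\mathcal Y$. This is the Mackey–Zimmer description of the ergodic measures of a group extension [Gl, Ch. 3].

**(D)** If $F$ is circle-valued and $\partial F\in\mathcal Y$, then either $F\in\mathcal Y$ or $E(F\mid\mathcal Y)=0$. Indeed, $E(F\mid\mathcal Y)/F$ is invariant, hence constant.

A factor $\mathcal X$ is a *tower over* a factor $\mathcal W$ if there is a chain $\mathcal W=\mathcal X_0\subset\dots\subset\mathcal X_d=\mathcal X$ and there are compact groups $G_i$ with
$$\mathcal X_i=\mathcal X_{i-1}\vee\sigma(\xi_i),\qquad\xi_i:\Omega\to G_i,\qquad\partial\xi_i\in\mathcal X_{i-1}.$$
For any factor $\mathcal V$, the same functions show that $\mathcal X\vee\mathcal V$ is a tower over $\mathcal W\vee\mathcal V$.

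By (M) we may, and always do, *normalise* a tower so that $\xi_i$ is Haar distributed and independent of $\mathcal X_{i-1}$. This replaces $G_i$ by a closed subgroup. Lie towers are exactly the towers over the trivial factor in which all $G_i$ are Lie groups.

Let $\pi(\mathcal X/\mathcal W)$ be the set of primes $\ell$ for which there is a circle-valued $F\in\mathcal X$ with
$$F\notin\mathcal W,\qquad\partial F\in\mathcal W,\qquad F^\ell\in\mathcal W.$$

**Proposition 4.1.** *Let $\mathcal X$ and $\mathcal Z$ be towers over $\mathcal W$. Suppose that $\mathcal X\cap\mathcal Z=\mathcal W$ and $\pi(\mathcal X/\mathcal W)\cap\pi(\mathcal Z/\mathcal W)=\emptyset$. Then $\mathcal X$ and $\mathcal Z$ are conditionally independent over $\mathcal W$.*

The statement is modelled on the theorems of Wielandt [Wi] and Roseblade [Ro] on permutability of subnormal subgroups. We do not use those theorems.

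### Three lemmas

In Lemmas 4.2–4.4, $\mathcal X$ and $\mathcal Z$ are towers that are *assumed* to be conditionally independent over $\mathcal W$. Their normalised coordinates are $\xi_i:\Omega\to G_i$ for $i\le d$, and $\zeta_j:\Omega\to M_j$ for $j\le d'$. Then $\mathcal W$ and all these coordinates are jointly independent. In particular,
$$\mathcal X_i\cap(\mathcal X_{i-1}\vee\mathcal Z)=\mathcal X_{i-1}.\tag{4.1}$$

Let $F\in\mathcal X_i\vee\mathcal Z_j$. For $g\in G_i$, define $F^g$ by the substitution $\xi_i\mapsto\xi_ig$; this does not depend on $j$. For $m\in M_j$, define $F^m$ by $\zeta_j\mapsto\zeta_jm$. These two actions preserve the measure, are continuous in $L^2$, and commute with each other and with $S$. A function fixed by $M_j$ is $\mathcal X_i\vee\mathcal Z_{j-1}$-measurable.

We study functions $F\in\mathcal X_i\vee\mathcal Z$, with values in a compact group $L$, that satisfy
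$$F\circ S=\phi F\psi^{-1}\quad\text{for some $L$-valued }\phi\in\mathcal X_i,\ \psi\in\mathcal Z.\tag{4.2}$$
We say that $F$ *splits* if $F=uv$ with $L$-valued $u\in\mathcal X$ and $v\in\mathcal Z$.

**Lemma 4.2.** *Let $i\ge1$. Suppose $F$ satisfies (4.2) and $F^gF^{-1}\in\mathcal X_i$ for all $g\in G_i$. Then $F=uF'$, where $u\in\mathcal X_i$ and $F'\in\mathcal X_{i-1}\vee\mathcal Z$. Moreover $F'$ satisfies (4.2) at level $i-1$, with the same $\psi$.*

*Proof.* Write $F=F(y,s,z)$, where $y$ represents $\mathcal X_{i-1}$, $s=\xi_i$ and $z=(\zeta_1,\dots,\zeta_{d'})$. These three variables are independent. By the hypothesis and Fubini's theorem,
$$F(y,s,z)F(y,s_0,z)^{-1}=F(y,s,z_0)F(y,s_0,z_0)^{-1}$$
for almost every $(y,s,z,s_0,z_0)$. Fix a typical $(s_0,z_0)$. Let $u$ be the right side, and let $F'=F(y,s_0,z)$. The function
$$\phi'=(u\circ S)^{-1}\phi u=(F'\circ S)\,\psi\,F'^{-1}$$
lies in $\mathcal X_{i-1}$ by (4.1). ∎

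**Lemma 4.3.** *Let $L$ be the circle, and let $F$ satisfy (4.2). Then $F^n$ splits for some $n\ge1$ all of whose prime factors lie in $\pi=\pi(\mathcal Z/\mathcal W)$.*

*Proof.* Let $B_i$ be the group of circle-valued functions satisfying (4.2) at level $i$, modulo the $\mathcal X_i$-measurable ones. Let $A_i\le B_i$ be the subgroup defined by $\partial F\in\mathcal X_i$. We write both groups additively.

By (4.1), $B_{i-1}$ embeds in $B_i$. The group $G_i$ acts on $B_i$ and on $A_i$. By Lemma 4.2, the fixed subgroups are $B_{i-1}$ and $A_{i-1}$ respectively. The action has four properties.

(i) *$(g-1)B_i\subset A_i$.* This holds because $\partial(F^g/F)=\phi^g/\phi\in\mathcal X_i$.

(ii) *Orbits are finite.* If $g$ moves the class of $F$, then $\int F^g\bar F=0$ by (i) and (D). By $L^2$-continuity the stabiliser is open, so it has finite index.

(iii) *Any product of $d'$ operators of the form $g-1$ annihilates $A_i$.* Suppose $F\in\mathcal X_i\vee\mathcal Z_j$ with $j\geq1$ and $\partial F\in\mathcal X_i$. For $m\in M_j$, the function $F^m/F$ is $S$-invariant, hence constant. Since the actions commute, $F^g/F$ is fixed by $M_j$. So it lies in $\mathcal X_i\vee\mathcal Z_{j-1}$. Now iterate.

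(iv) *If $\ell\notin\pi$, then no $A_i$ has an element of order $\ell$.* For $i=0$ this is the definition of $\pi$. Given such an element of $A_i$, apply operators $g-1$ for as long as the result can be kept nonzero. By (iii) we reach a fixed element of order $\ell$. It lies in $A_{i-1}$, and induction applies.

Now let $v\in B_i$ and $g\in G_i$. By (ii), $(g^s-1)v=0$ for some $s\ge1$. By (i) and (iii), $(g-1)^{d'+1}v=0$. The greatest common divisor of $t^s-1$ and $(t-1)^{d'+1}$ in $\mathbb Q[t]$ is $t-1$. Hence $(g-1)v$ has finite order. By (i) and (iv), the prime factors of this order lie in $\pi$.

By (ii) there are only finitely many elements $(g-1)v$. So some $n$ with prime factors in $\pi$ annihilates them all, and then $nv\in B_{i-1}$. Repeating the argument, we reach $B_0$, whose elements are represented by $\mathcal Z$-measurable functions. ∎

**Lemma 4.4.** *Let $L$ have trivial centre, and let $F$ satisfy (4.2). Suppose that $\psi=\partial\zeta$, where $\zeta:\Omega\to L$ is Haar distributed and independent of $\mathcal X\vee\mathcal Z$. Then $F$ splits.*

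*Proof.* We first claim that every $L$-valued $D\in\mathcal X\vee\mathcal Z$ with $D\circ S=\phi D\phi^{-1}$ equals $1$.

The function $\omega=F\zeta$ is Haar distributed and independent of $\mathcal X\vee\mathcal Z$, and $\omega\circ S=\phi\omega$. So $\omega^{-1}D\omega$ is invariant, and equals a constant $c$. Then $D=\omega c\omega^{-1}$ is independent of itself, hence constant. Thus $c$ is central, and $D=1$.

Now let $i\ge1$, $g\in G_i$ and $C=F^gF^{-1}$. Then $C\circ S=\phi^gC\phi^{-1}$. Suppose $C\in\mathcal X_i\vee\mathcal Z_j$ with $j\ge1$, and let $m\in M_j$. Then $C^m$ satisfies the same equation as $C$, so the claim applies to $D=C^{-1}C^m$. Hence $C^m=C$ for all $m$, which gives $C\in\mathcal X_i\vee\mathcal Z_{j-1}$. Descending in $j$, we get $C\in\mathcal X_i$.

Lemma 4.2 now lowers $i$ by one and keeps $\psi$. Induction on $i$ finishes the proof. ∎

### Proof of Proposition 4.1

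Use the same notation for the coordinates of the two towers, and suppose the conclusion fails. Choose $(i,j)$, with $i+j$ minimal, such that $\mathcal X_i$ and $\mathcal Z_j$ are not conditionally independent over $\mathcal W$. Then $i,j\ge1$. Put $\mathcal Y=\mathcal X_{i-1}\vee\mathcal Z_{j-1}$. By minimality, each of $\xi_i$ and $\zeta_j$ is independent of $\mathcal Y$.

Apply (M) to $(\xi_i,\zeta_j)$ over $\mathcal Y$. We obtain $(u_1,u_2)\in\mathcal Y$ and a closed subgroup $\Gamma\le G_i\times M_j$ that projects onto both factors. The subgroup is proper, since otherwise $\mathcal W$ and all coordinates of $\mathcal X_i$ and $\mathcal Z_j$ would be jointly independent.

By Goursat's lemma there are a nontrivial compact group $L$ and continuous surjective homomorphisms $\rho:G_i\to L$ and $\rho':M_j\to L$ such that $\rho(g)=\rho'(m)$ for all $(g,m)\in\Gamma$.

After passing to a nontrivial quotient, we may assume that $L$ is either a closed subgroup of the circle or has trivial centre. To see this, first pass to a nontrivial Lie quotient. If it is disconnected, it has a finite simple quotient. If it is connected and abelian, it has a circle quotient. If it is connected and non-abelian, its adjoint group has trivial centre.

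Put $\xi=\rho(\xi_i)$ and $\zeta=\rho'(\zeta_j)$. Then
$$F:=\xi\zeta^{-1}=\rho(u_1)\rho'(u_2)^{-1}\in\mathcal Y,\qquad F\circ S=(\partial\xi)F(\partial\zeta)^{-1}.$$
We apply the lemmas to the conditionally independent towers $\mathcal X_{i-1}$ and $\mathcal Z_{j-1}$. If $L$ has trivial centre, then $F$ splits by Lemma 4.4. If $L$ lies in the circle, regard $F$ as circle-valued. Apply Lemma 4.3 twice, exchanging the roles of the two towers. Then $F^n$ and $F^{n'}$ split for two coprime integers $n,n'$, so $F$ splits.

In either case $\xi\zeta^{-1}=uv$ with $u\in\mathcal X_{i-1}$ and $v\in\mathcal Z_{j-1}$. Therefore
$$u^{-1}\xi=v\zeta\in\mathcal X\cap\mathcal Z=\mathcal W,$$
and so $\xi\in\mathcal X_{i-1}$. But $\xi$ is nonconstant and independent of $\mathcal X_{i-1}$. This is a contradiction. ∎

## 5. Proof of Theorem C

Joinings lift from a factor to an extension. Orthogonality to the $T^k$-invariant functions also lifts, by the mean ergodic theorem. So we may assume that $(X,\mathcal B,\nu,T)$ is itself a Lie tower, with levels $\mathcal B_i$, coordinates $\xi_i$ and groups $G_i$.

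Let $\Lambda\subset\mathbb T$ be its group of eigenvalues. For $\theta\in\Lambda$, fix a circle-valued $\chi_\theta$ with $\chi_\theta\circ T=e(\theta)\chi_\theta$.

*The group $\Lambda$ is finitely generated.* Indeed, by ergodicity $G_i$ acts on each eigenfunction of $\mathcal B_i$ by a character. This character is trivial exactly when the eigenfunction is $\mathcal B_{i-1}$-measurable. So $\Lambda(\mathcal B_i)/\Lambda(\mathcal B_{i-1})$ embeds in the character group of $G_i$, which is finitely generated.

Let $k$ be the order of the torsion subgroup of $\Lambda$. Then $T^p$ is ergodic for $p>k$. The eigenvalue group of $T^q$ is $q\Lambda$. By Bézout's identity,
$$\theta\in\Lambda\setminus q\Lambda,\quad\ell\ne q\quad\Longrightarrow\quad\ell\theta\in\Lambda\setminus q\Lambda.\tag{5.1}$$

The next lemma is the key step. It dominates a joining of $T^p$ and $T^q$ by a self-joining of $T$ itself.

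**Lemma 5.1.** *Let $p,q>k$ be distinct, and let $\lambda$ be an ergodic joining of $T^p$ and $T^q$. Then there is a self-joining $\eta$ of $(X,\nu,T)$ such that, for all $f,g\in L^2(\nu)$:*

*(a) $\big|\int f\otimes g\,d\lambda\big|^2\le\|g\|_2^2\int f\otimes\bar f\,d\eta$;*

*(b) $\int\chi_\theta\otimes g\,d\eta=0$ for all $\theta\in\Lambda\setminus q\Lambda$.*

*Proof.* Let $\Omega=X\times X\times\{0,\dots,p-1\}$, and let $\mathbb P$ be the product of $\lambda$ and the uniform measure. Define
$$S(x,z,j)=\begin{cases}(x,z,j+1),&j<p-1,\\(T^px,T^qz,0),&j=p-1.\end{cases}$$
This system is ergodic. The map $\tau(x,z,j)=T^jx$ is a factor map onto $(X,\nu,T)$, and $\tau$ is independent of $j$.

Put $\mathcal X=\sigma(\tau)$ and $\mathcal Z=\sigma(z,j)$. Both are towers over the trivial factor. For $\mathcal Z$, use first the coordinate $j\in\mathbb Z/p\mathbb Z$ and then the coordinates $\xi_i(z)$. Let $\epsilon=e(j/p)$, which is an eigenfunction of $S$.

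Call a factor $\mathcal W$ of $\Omega$ *admissible* if
$$\epsilon\notin\mathcal X\vee\mathcal W\qquad\text{and}\qquad\chi_\theta\circ\tau\notin\mathcal Z\vee\mathcal W\ \text{ for all }\theta\in\Lambda\setminus q\Lambda.$$

The trivial factor is admissible. The first condition holds by independence. For the second, suppose $\chi_\theta\circ\tau=b(z,j)$. Then $b(\cdot,0)$ is an eigenfunction of $T^q$ with eigenvalue $p\theta$. So $p\theta\in q\Lambda$, and $\theta\in q\Lambda$ by (5.1).

By (D), admissibility says that $\epsilon\perp L^2(\mathcal X\vee\mathcal W)$ and that the listed functions $\chi_\theta\circ\tau$ are orthogonal to $L^2(\mathcal Z\vee\mathcal W)$. So the join of a chain of admissible factors is admissible. By Zorn's lemma there is a maximal admissible factor $\mathcal W$. Put $\mathcal X^*=\mathcal X\vee\mathcal W$ and $\mathcal Z^*=\mathcal Z\vee\mathcal W$. These are towers over $\mathcal W$, and we check the hypotheses of Proposition 4.1 for them.

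First, $\mathcal X^*\cap\mathcal Z^*$ is admissible and contains $\mathcal W$, so it equals $\mathcal W$.

Next we need an observation. Let $\mathcal Y$ be a factor, and let $F$ be circle-valued with $\partial F,F^\ell\in\mathcal Y$. Then every circle-valued eigenfunction $\chi\in\mathcal Y\vee\sigma(F)$ satisfies $\chi^\ell\in\mathcal Y$. Indeed, the spaces $F^iL^2(\mathcal Y)$ span $L^2(\mathcal Y\vee\sigma(F))$. So $E(\chi F^{-i}\mid\mathcal Y)\ne0$ for some $i$, and then $\chi F^{-i}\in\mathcal Y$ by (D).

Suppose $F$ witnesses that $\ell\in\pi(\mathcal X^*/\mathcal W)$, with $\ell\ne q$. Adjoining $F$ to $\mathcal W$ does not change $\mathcal X^*$. By the observation and (5.1), no $\chi_\theta\circ\tau$ with $\theta\notin q\Lambda$ is $\mathcal Z^*\vee\sigma(F)$-measurable. So $\mathcal W\vee\sigma(F)$ is admissible, which contradicts maximality. Thus $\pi(\mathcal X^*/\mathcal W)\subset\{q\}$.

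In the same way $\pi(\mathcal Z^*/\mathcal W)\subset\{p\}$, because $\epsilon$ is a power of $\epsilon^\ell$ when $\ell\ne p$.

By Proposition 4.1, $\mathcal X^*$ and $\mathcal Z^*$ are conditionally independent over $\mathcal W$. Put $Qf=E(f\circ\tau\mid\mathcal W)$. Then
$$\int f\otimes g\,d\lambda=\int(f\circ\tau)\,g(z)\,p1_{\{j=0\}}\,d\mathbb P=\int Qf\cdot g(z)\,p1_{\{j=0\}}\,d\mathbb P.$$
For $0<i<p$ we have $\epsilon^i\notin\mathcal W$, so $E(\epsilon^i\mid\mathcal W)=0$ by (D). Hence $j$ is independent of $\mathcal W$. Cauchy–Schwarz for the probability measure $p1_{\{j=0\}}\mathbb P$ now bounds the last integral by $\|Qf\|_2\|g\|_2$.

Define $\eta$ by $\int f\otimes g\,d\eta=\int Qf\cdot Qg\,d\mathbb P$. This is the law of two copies of $\tau$ that are conditionally independent over $\mathcal W$. It is $T\times T$-invariant because $Q(f\circ T)=(Qf)\circ S$. We have just proved (a). Part (b) holds because $Q\chi_\theta=0$ for $\theta\notin q\Lambda$. ∎

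The next lemma is a variant of Furstenberg's argument for unique ergodicity of group extensions [Fu].

**Lemma 5.2.** *Let $\eta$ be a self-joining of $(X,\nu,T)$ with $\int\chi_\theta\otimes g\,d\eta=0$ for all irrational $\theta\in\Lambda$ and all $g\in L^2(\nu)$. Then $\int f\otimes g\,d\eta=0$ whenever $f$ is orthogonal to the $T^k$-invariant functions.*

*Proof.* Let $\mathcal I$ be the $\sigma$-algebra of $T^k$-invariant sets. It has $k$ atoms of equal measure, and $L^2(\mathcal I)$ is spanned by the $\chi_\theta$ with $\theta$ rational. On $\mathcal I\otimes\mathcal B$, the measure $\eta$ therefore has a density $w\le k$ with respect to $\nu\times\nu$. This density is $T\times T$-invariant. It suffices to prove that
$$\eta=w\cdot(\nu\times\nu)\tag{5.2}$$
on all of $\mathcal B\otimes\mathcal B$.

Let $\mathcal K$ be the Kronecker factor, which is generated by all the $\chi_\theta$. Testing against $\chi_\theta\otimes g$ shows that (5.2) holds on $\mathcal K\otimes\mathcal B$. Since $\mathcal B$ is a tower over $\mathcal K$, we can argue by induction. Suppose (5.2) holds on $\mathcal Y\otimes\mathcal B$ for a level $\mathcal Y\supset\mathcal K$, and let $\xi$ be the next normalised coordinate.

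Let $\rho$ be a nontrivial irreducible unitary representation of the corresponding group. Writing $x$ for the first variable, put
$$A=E_\eta\big(\rho(\xi(x))\mid\mathcal Y\otimes\mathcal B\big).$$
Then $A\circ(T\times T)=\rho(\partial\xi(x))A$ holds $\eta$-almost everywhere. Both sides are $\mathcal Y\otimes\mathcal B$-measurable, so this also holds $\nu\times\nu$-almost everywhere on $\{w>0\}$. Hence $\rho(\xi(x))^{-1}Aw$ is an invariant function of the product system $(X\times X,\nu\times\nu,T\times T)$.

Invariant functions of the product system are $\mathcal K\otimes\mathcal K$-measurable. So this function equals its $\nu\times\nu$-conditional expectation on $\mathcal Y\otimes\mathcal B$. That expectation is $0$, because $\xi$ is Haar distributed and independent of $\mathcal Y$. Thus $A=0$ holds $\eta$-almost everywhere.

By the Peter–Weyl theorem, $\xi(x)$ is therefore Haar distributed and independent of $\mathcal Y\otimes\mathcal B$ under $\eta$. The same is true under $w\cdot(\nu\times\nu)$. This proves (5.2) at the next level. ∎

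*Proof of Theorem C.* Suppose the theorem fails for $f$. Then there are $\delta>0$, primes $q_n\to\infty$ and $p_n>k$ with $p_n\ne q_n$, joinings $\lambda_n$ of $T^{p_n}$ and $T^{q_n}$, and functions $g_n$ with $\|g_n\|_2\le1$, such that $|\int f\otimes g_n\,d\lambda_n|>\delta$. Both powers are ergodic, so the ergodic components of $\lambda_n$ are again joinings. We may therefore take $\lambda_n$ ergodic.

Lemma 5.1 gives self-joinings $\eta_n$ with $\int f\otimes\bar f\,d\eta_n\ge\delta^2$. By compactness of the space of self-joinings, a subsequence converges to a self-joining $\eta$ on all tensor products of $L^2$ functions.

Since $\Lambda$ is finitely generated, each irrational $\theta\in\Lambda$ lies in $q\Lambda$ for only finitely many primes $q$. So $\eta$ satisfies the hypothesis of Lemma 5.2, and $\int f\otimes\bar f\,d\eta=0$. This is a contradiction. ∎

## 6. Proof of Theorem B

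The functions $f$ satisfying (1.2) form a closed subspace of $C(X)$. By the Peter–Weyl theorem we may therefore assume that $G$ is a Lie group. We may also replace $G$ by $G\times S^1$, $\phi$ by $(\phi,1)$, and $f$ by $(x,s)\mapsto sf(x)$. The supremum in (1.2) is then attained at a point where the average is real and nonnegative.

**Invariant measures.** Let $R_g$ denote right translation by $g$ in the $G$-coordinate. It commutes with $T$. Fix a $T$-ergodic measure $\nu$. For any invariant measure $\nu'$, the average $\int R_g\nu'\,dg$ is the product of the invariant measure of $Y$ with Haar measure. By uniqueness of the ergodic decomposition, every $T$-ergodic measure has the form $R_g\nu$.

The system $(X,\nu,T)$ is a factor of a Lie tower. To see this, let $\tilde Y$ be a Lie tower extending $Y$. Take a typical ergodic component of the relatively independent joining of $X$ and $\tilde Y$ over $Y$. It extends $(X,\nu,T)$. It is generated by $\tilde Y$ and the $G$-coordinate, so it is a Lie tower by (M).

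Let $k$ be given by Theorem C, and let $p>k$. If $\nu'$ is $T^p$-ergodic, then $\frac1p\sum_{i<p}T^i\nu'$ is $T$-ergodic, so it equals some $R_g\nu$. That measure is $T^p$-ergodic, so it equals $\nu'$. Hence, for distinct $p,q>k$, every ergodic $T^p\times T^q$-invariant measure has the form $(R_g\times R_{g'})\lambda$, where $\lambda$ is a joining of $T^p$ and $T^q$ with marginals $\nu$.

Let $u\in C(X)$ and $v=u-u\circ T^k$. The family $\{v\circ R_g:g\in G\}$ is compact in $L^2(\nu)$ and orthogonal to the $T^k$-invariant functions. The quantity in Theorem C is $1$-Lipschitz in $f$, so it tends to zero uniformly on this family. By ergodic decomposition,
$$\sup_\lambda\Big|\int v\otimes\bar v\,d\lambda\Big|\to0\qquad(p,q\to\infty,\ p\ne q),\tag{6.1}$$
where $\lambda$ now runs over *all* $T^p\times T^q$-invariant probability measures.

**Almost-orbits.** We use the device of concatenating orbit segments from [ALR, AKLR]. Call $(x_n)$ an *almost-orbit* if $x_{n+1}=Tx_n$ for all $n$ outside a set of density zero. For such a sequence, every limit point of $\mathbb E_{n\le N}\delta_{(x_{pn},x_{qn})}$ is $T^p\times T^q$-invariant. By (6.1) and Lemma 2.1, $\mathbb E_{n\le N}\mu(n)v(x_n)\to0$.

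For each fixed $i\geq1$, the function $f-f\circ T^{-ki}$ has the form $u-u\circ T^k$. Hence
$$\mathbb E_{n\le N}\mu(n)f(x_n)=\mathbb E_{n\le N}\mu(n)f(T^{-ki}x_n)+o(1)=\mathbb E_{n\le N}\mu(n+ki)f(x_n)+o(1).$$
Average this over $i\le H$, and use
$$\mathbb E_{i\le H}\mu(n+ki)=\sum_{b=0}^{k-1}\mathbb E_{r\le kH}\,\mu(n+r)e(br/k).$$
Then (2.1) gives
$$\mathbb E_{n\le N}\mu(n)f(x_n)\to0\quad\text{for every almost-orbit }(x_n).\tag{6.2}$$

**Conclusion.** Let $A_H(n)$ denote the supremum in (1.2), and suppose that (1.2) fails. Then there are $\delta>0$, $H_i\to\infty$ and $N_i$ such that $N_{i-1}+H_i=o(N_i)$ and $\mathbb E_{n\le N_i}A_{H_i}(n)>\delta$. Some residue class $c_i$ modulo $H_i$ satisfies
$$H_i\sum_{n\le N_i,\ n\equiv c_i}A_{H_i}(n)>\delta N_i.$$
On each block $(n,n+H_i]\subset(N_{i-1},N_i]$ with $n\equiv c_i$, put $x_{n+r}=T^rx$, where $x$ is chosen so that $\mathbb E_{r\le H_i}\mu(n+r)f(T^rx)=A_{H_i}(n)$. At all other indices, continue the current orbit.

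The block lengths tend to infinity, so this is an almost-orbit. It satisfies $\operatorname{Re}\mathbb E_{n\le N_i}\mu(n)f(x_n)\ge\delta-o(1)$, which contradicts (6.2). This proves (1.2).

Uniform disjointness follows from the bound $|\mathbb E_{n\le N}\mu(n)f(T^nx)|\le\mathbb E_{n\le N}A_H(n)+O(\|f\|_\infty H/N)$. ∎

## 7. Proof of Proposition D

Suppose (1.3) fails. Then for some $\delta>0$ its limsup exceeds $5\delta$ for arbitrarily large $H$. Write $\Delta^2w(n)=w(n+2)-2w(n+1)+w(n)$.

**Claim.** *Given $\varepsilon>0$ and $M$, there are arbitrarily large $N$ and finitely supported $w:\mathbb Z\to\mathbb R$ such that $w(n)=0$ for $n\le M$, $|\Delta^2w|\le\varepsilon$, and $\operatorname{Re}\mathbb E_{n\le N}\mu(n)e(w(n))>4\delta$.*

Choose a residue class as in Section 6. For arbitrarily large $N$ we get consecutive blocks $I_1,\dots,I_s\subset(M,N]$ of length $H$, covering all but $O(M+H)$ points of $[1,N]$, and real affine functions $l_j$ with
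$$\operatorname{Re}\sum_j\sum_{n\in I_j}\mu(n)e(l_j(n))\ge5\delta N-O(M+H).$$
Put $l_0=0$. We may add to each $l_j$ an affine function with integer coefficients. So we may arrange that the slope of $l_j-l_{j-1}$, and its value at the start of $I_j$, are at most $1$ in modulus.

Let $w=0$ before $I_1$. Let $w=l_j$ on $I_j$, except that on the first $L$ points of $I_j$ we pass from $l_{j-1}$ to $l_j$ using a fixed smooth cutoff rescaled to length $L$. Then $\Delta^2w=O(1/L)$. After $I_s$, pass from $l_s$ to $0$ in the same way, over an interval long enough to keep $|\Delta^2w|\le\varepsilon$. Taking $L$ large, then $H$ large, and then $N$ large proves the claim.

Put $N_0=1$, and apply the claim successively with $\varepsilon=2^{-i}$ and $M=N_{i-1}$ to obtain $N_i$ and $w_i$. At each stage set
$$W_i(x)=\sum_nw_i(n)\,b_i(x-n\alpha),$$
where $b_i:\mathbb T\to[0,1]$ is continuous, is supported on an arc, and has $b_i(0)=1$. Consider the translates of this arc by $n\alpha$, for $n$ in a finite interval containing $[0,N_i]$ and the supports of $w_i$ and $\Delta^2w_i$. Choose the arc so short that these translates are disjoint and have total length below $\delta2^{-i}$.

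By equidistribution, we may take $N_i$ so large that $n\alpha$ lies in the arcs of the earlier stages for at most $\delta N_i$ values of $n\le N_i$.

The series
$$h(x)=\sum_i\big(W_i(x+2\alpha)-2W_i(x+\alpha)+W_i(x)\big)$$
converges uniformly, since its $i$-th term is bounded by $2^{-i}$. For $n\ge0$, the sum $z_n=\sum_iW_i(n\alpha)$ is finite. It satisfies $z_0=z_1=0$ and $\Delta^2z_n=h(n\alpha)$. So $z_n$ is, modulo $1$, the last coordinate of the $n$-th iterate of $(0,0,0)$.

Finally, $z_n=w_i(n)$ for all but at most $\delta N_i$ values of $n\le N_i$. Hence $\operatorname{Re}\mathbb E_{n\le N_i}\mu(n)e(z_n)>2\delta$ for all $i$, and the map is not Möbius disjoint. ∎
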